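\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Spectral asymptotics for arbitrary polynomial fields]
{Spectral asymptotics of Schr\"odinger operators with arbitrary polynomial magnetic and electric fields}
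\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Schr\"odinger operator on $L^2(\bR^n)$ with polynomial potentials, electric potential bounded below, and discrete spectrum has counting function $\la^\theta P(\log\la)+O(\la^{\theta-\eps})$. Here $\theta$ is rational and $P$ is a nonzero polynomial of degree less than $n$. No homogeneity or nondegeneracy is assumed. The leading term is an integral over coadjoint orbits, and the same law holds for positive Rockland operators in all infinite-dimensional irreducible representations of graded nilpotent groups. As an application, we show that the formula conjectured by Boyarchenko and Levendorskii is true for homogeneous potentials, with a corrected constant, and false for quasi-homogeneous potentials in every dimension $n\ge3$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

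\section{Introduction}

\subsection{}
Consider on $L^2(\bR^n)$ the operator
\begin{equation}\label{e:H}
H=-\sum_{j=1}^n\bigl(\partial_j+ia_j(x)\bigr)^2+V(x),
\end{equation}
where $a_j$ and $V$ are real polynomials and $V$ is bounded below. Its magnetic field $B$ has components $b_{jk}=\partial_ja_k-\partial_ka_j$. By a theorem of Helffer and Mohamed \cite{HM}, the spectrum is discrete exactly when
\[
\Psi^*(x)=\sum_\ga|\partial^\ga V(x)|^{1/(|\ga|+2)}+\sum_{\ga,j,k}|\partial^\ga b_{jk}(x)|^{1/(|\ga|+2)}
\]
tends to infinity with $|x|$. In that case Mohamed and Nourrigat \cite{MN} determined the counting function $N(\la,H)$ up to a bounded factor.

An asymptotic equivalent has been found under additional hypotheses. Regularly growing fields are covered by the formulas of Weyl and Colin de Verdi\`ere \cite{CdV}. Various classes of degenerate potentials were treated by Robert \cite{Ro}, Simon \cite{Si1}, Solomyak \cite{So} and Levendorskii \cite{Le}. More recently, Camus and Rautenberg \cite{CR} treated products of powers of the coordinates, and Carlen, Frank and Larson \cite{CFL} treated separately homogeneous potentials. In these works the geometry of the degeneration is prescribed in advance.

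\subsection{}
Boyarchenko and Levendorskii \cite{BL} proposed a single formula for all quasi-homogeneous fields. They attach to $H$ a nilpotent Lie algebra $\fg_H$ and a coadjoint orbit $\Om$ with Kostant measure $\mu_\Om$, and form the weak limit
\begin{equation}\label{e:mu0}
\mu_0=\lim_{\la\to+\infty}\la^{-\alpha}(\log\la)^{-\beta}\mu_\Om(\la\,\cdot\,).
\end{equation}
It induces a measure $\nu_0$ on the set of coadjoint orbits $\Theta$, each of which carries a model operator $H_\Theta$. Their conjecture is
\begin{equation}\label{e:conj}
N(\la,H)\sim\kappa\,(\log\la)^\beta\int N(\la,H_\Theta)\,d\nu_0(\Theta),
\end{equation}
together with a rule for the constant $\kappa$ (see \S\ref{ss:conj}). They confirm it in the regular cases, for weakly degenerate electric potentials, and in several degenerate examples.

\subsection{}
We prove that \emph{every} operator \eqref{e:H} with discrete spectrum satisfies
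\begin{equation}\label{e:main}
N(\la,H)=\la^\theta P(\log\la)+O(\la^{\theta-\eps})
\end{equation}
for some $\eps>0$ and some nonzero polynomial $P$. The leading term has the shape \eqref{e:conj}, always with $\kappa=1$, provided that the scalar dilations in \eqref{e:mu0} are replaced by graded dilations of a larger Lie algebra. There is then no need to separate weak, intermediate and strong degeneration. Formula \eqref{e:main} also contains all the lower powers of the logarithm, and its remainder saves a power of $\la$. We do not try to optimize $\eps$; for regular symbols explicit remainders are available (see, e.g., \cite{TS}).

For homogeneous fields the two scalings differ only by a change of parameter. This proves \eqref{e:conj} in that case and shows that the proposed rule for $\kappa$ must be corrected. For quasi-homogeneous fields, \eqref{e:conj} can give the wrong power of $\la$.

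\subsection{}
The method applies to other nilpotent groups. For a sublaplacian in an irreducible representation, L\'evy-Bruhl, Mohamed and Nourrigat \cite{LMN} bounded the counting function on both sides by the Kostant measure of a graded ball. Ter Elst and Robinson \cite{ER} extended such bounds to positive Rockland operators, and Manchon \cite{Ma} obtained a Weyl formula for elliptic operators. The relevance of graded dilations is thus already visible in \cite{LMN,ER}. We replace those two-sided bounds by \eqref{e:main}.

The closest result of comparable generality that we know is due to Colin de Verdi\`ere, Hillairet and Tr\'elat \cite[Theorem II.2]{CHT}. For real analytic sub-Riemannian Laplacians on compact manifolds they expand the heat trace and deduce $N(\la)\sim C\la^\ga(\log\la)^k$ from Karamata's theorem. That route does not yield a power saving for $N(\la)$. We work instead with the zeta function and bound it on vertical lines.

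\subsection{}
Section \ref{s:main} contains the statements. The asymptotic formulas are proved in Section \ref{s:proof}. Section \ref{s:hom} deals with homogeneous potentials, and Section \ref{s:ex} with examples, including the counterexamples. A trace identity is proved in Appendix \ref{s:A}, and the results on polynomial measures in Appendix \ref{s:B}.

\subsection{Notation and terminology}
Weak convergence of measures is tested on continuous functions of compact support. We write $\meas$ for Lebesgue measure, and $f\asymp g$ if $f/g$ lies between two positive constants. The letter $C$ denotes positive constants that may change from line to line. Statements in \cite{BL} are quoted and numbered as in the 2004 preprint.

\section{Main results}\label{s:main}

\subsection{The space of fields and its Lie algebra}
Fix $m\ge1$ no smaller than the degrees of $V$ and $B$. Let $\cP$ be the vector space of all pairs $q=(V,B)$ consisting of a real polynomial and a closed real polynomial $2$-form on $\bR^n$, both of degree at most $m$. Fix a norm $|q|$ on $\cP$, and let $\cP_+$ be the closed cone where $V\ge0$. We write $H_q$ for the operator with fields $q$, and reserve the letter $p$ for the fields of the given operator $H$. Translations and dilations act on the components of $q$ by
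\[
(\tau_xq)(u)=q(x+u),\qquad(\de_tq)(u)=t\,q(t^{1/2}u).
\]
They satisfy $\tau_x\de_t=\de_t\tau_{t^{1/2}x}$.

Let $\fg=\bR L_1\oplus\dots\oplus\bR L_n\oplus\cP^*$, with brackets in $\cP^*$ given by
\[
[L_j,L_k](q)=b_{jk}(0),\quad[L_j,Y](q)=Y(\partial_jq),\quad[Y,Y']=0\qquad(Y,Y'\in\cP^*).
\]
The Jacobi identity follows from $dB=0$, and $\fg$ is nilpotent. Define $L_0\in\cP^*$ by $L_0(q)=V(0)$. For a coadjoint orbit $\Theta$, let $H_\Theta$ be the image of $-\sum_{j=1}^n L_j^2-iL_0$ in the irreducible representation attached to $\Theta$ by Kirillov's theory \cite{Ki}. Let $\mu_\Theta$ be the Kostant measure, that is, the Liouville measure of $\Theta$ divided by $(2\pi)^{\dim\Theta/2}$. We identify $\fg^*$ with $\bR^n\times\cP$ and put $\de_t(\xi,q)=(t^{1/2}\xi,\de_tq)$.

The algebra $\fg_H$ of \cite{BL} is the image of $\fg$ under $L_j\mapsto\partial_j+ia_j$, $Y\mapsto iY(\tau_xp)$. Hence $\fg_H^*\subset\fg^*$, and orbits, Kostant measures and the operators $H_\Theta$ may be computed in either space \cite[Proposition 2.6]{BL}. We use $\fg^*$ because $\de_t$ need not preserve $\fg_H^*$. If $H$ has discrete spectrum, its orbit is
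\[
\Om=\{(\xi,\tau_xp)\mid\xi,x\in\bR^n\},\qquad\mu_\Om=(2\pi)^{-n}d\xi\,dx
\]
\cite[Propositions 2.7, 2.8]{BL}. Therefore
\begin{align}
\mu_\Om(\de_\la\,\cdot\,)&=(2\pi)^{-n}d\xi\otimes\sg_\la,&\sg_\la(A)&=\la^{n/2}\meas\{x\mid\tau_xp\in\de_\la A\},\label{e:sg}\\
\mu_\Om(\la\,\cdot\,)&=\la^n(2\pi)^{-n}d\xi\otimes\sg^0_\la,&\sg_\la^0(A)&=\meas\{x\mid\tau_xp\in\la A\}.\label{e:sg0}
\end{align}
The measures $\sg_\la$ and $\sg_\la^0$ are invariant under all $\tau_x$.

Every locally finite measure $\mu$ on the dual of a nilpotent Lie algebra that is invariant under the coadjoint action can be written uniquely as $\int\mu_\Theta\,d\nu(\Theta)$ \cite[Proposition 2.12]{BL}. We call $\nu$ the \emph{quotient measure} of $\mu$. The next identity is proved in Appendix \ref{s:A}.

\begin{prop}\label{p:trace}
Let $\sg$ be a locally finite measure on $\cP_+$, invariant under all $\tau_x$, and let $\nu$ be the quotient measure of $(2\pi)^{-n}d\xi\otimes\sg$. Then for $t>0$,
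\[
\int\Tr e^{-tH_\Theta}\,d\nu(\Theta)=\int e^{-tH_q}(0,0)\,d\sg(q).
\]
\end{prop}

\subsection{The asymptotic formula}
Our main result is the following.

\begin{thm}\label{t:main}
Let $H$ be an operator \eqref{e:H} with discrete spectrum. There are a rational number $\theta>n/2$ and an integer $0\le\ell\le n-1$ with the following properties.
\begin{enumerate}[(a)]
\item The weak limit
\[
\mu_\infty=\lim_{\la\to+\infty}\la^{-\theta}(\log\la)^{-\ell}\mu_\Om(\de_\la\,\cdot\,)
\]
exists and is nonzero. It equals $(2\pi)^{-n}d\xi\otimes\sg$, where $\sg$ is a measure on $\cP_+$ with $\sg(\de_tA)=t^{\theta-n/2}\sg(A)$.
\item Formula \eqref{e:main} holds with some $\eps>0$ and a polynomial $P$ of degree exactly $\ell$. The leading coefficient of $P$ is
\[
C_H=\frac1{\Gamma(\theta+1)}\int e^{-H_q}(0,0)\,d\sg(q)\in(0,\infty).
\]
\item If $\nu_\infty$ is the quotient measure of $\mu_\infty$, then $\int N(\la,H_\Theta)\,d\nu_\infty=C_H\la^\theta$ for all $\la>0$. Consequently
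\[
N(\la,H)\sim(\log\la)^\ell\int N(\la,H_\Theta)\,d\nu_\infty(\Theta).
\]
\end{enumerate}
\end{thm}

\subsection{Arbitrary nilpotent groups}
In this subsection $\fg=\bigoplus_{j\ge1}\fg_j$ is any finite-dimensional graded real Lie algebra, and $G=\exp\fg$. A \emph{positive Rockland operator} of degree $d$ is a homogeneous element $\cR$ of degree $d$ in the complexified enveloping algebra that is nonnegative on $L^2(G)$ and injective on the smooth vectors of each nontrivial irreducible unitary representation. Let $\de_t$ act on $\fg_j^*$ by $t^{j/d}$, and let $\cR_\Theta$ be the image of $\cR$ in the representation attached to an orbit $\Theta$.

\begin{thm}\label{t:rock}
Let $\Om$ be a coadjoint orbit of positive dimension. For some rational $\theta>0$ and some integer $0\le\ell<\dim\Om$, the measures $\la^{-\theta}(\log\la)^{-\ell}\mu_\Om(\de_\la\,\cdot\,)$ have a nonzero weak limit $\mu_\infty$. Moreover, for some $\eps>0$,
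\[
N(\la,\cR_\Om)=\la^\theta P(\log\la)+O(\la^{\theta-\eps}).
\]
The polynomial $P$ has degree $\ell$ and leading coefficient $\int N(1,\cR_\Theta)\,d\nu_\infty(\Theta)$, where $\nu_\infty$ is the quotient measure of $\mu_\infty$.
\end{thm}

This covers $-\sum X_j^2$ for any generators $X_j$ of any nilpotent Lie algebra, graded or not. Indeed, one can pull the representation back to a free nilpotent group, where this element is a positive Rockland operator.

\subsection{The conjectures of Boyarchenko and Levendorskii}\label{ss:conj}
The fields $p$ are \emph{quasi-homogeneous} if $p(t^{w_1}x_1,\dots,t^{w_n}x_n)=t\,p(x)$ for all $t>0$, with positive rational weights $w_j$. They are \emph{homogeneous of degree $d$} if one can take all $w_j=1/d$. Define $\Phi^*$ like $\Psi^*$, but with every exponent equal to $1/2$, and put
\[
G_1(\la)=\meas\{\Phi^*\le\la\},\qquad G_2(\la)=\meas\{\Psi^*\le\la\}.
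\]
Both conjectures of \cite{BL} concern quasi-homogeneous fields and discrete spectrum. Conjecture 1 asserts that the limit \eqref{e:mu0} exists and is nonzero for some $\alpha>0$ and some integer $\beta\ge0$, and that \eqref{e:conj} holds with some $\kappa\ge1$. Conjecture 2 asserts the following alternative. Either $G_2/G_1\to\infty$ (\emph{strong degeneration}) and $\kappa=1$, or $G_2/G_1$ is bounded and converges to $\kappa$.

\begin{thm}\label{t:conj}
\begin{enumerate}[(a)]
\item For every coadjoint orbit of positive dimension of every nilpotent Lie algebra, the limit \eqref{e:mu0} exists and is nonzero for suitable $\alpha,\beta$.
\item Let $H$ have discrete spectrum and homogeneous fields of degree $d$. Then Conjecture 1 holds with
\[
\kappa=(1+d/2)^\beta,
\]
and $G_2/G_1$ tends either to $\kappa$ or to $\infty$. Thus Conjecture 2 fails for $H$ precisely when the degeneration is strong and $\beta>0$.
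\item This failure occurs for $-\Delta+x_1^2x_2^2x_3^4$ on $\bR^3$, where $\kappa=5$.
\item Conjecture 1 is false in every dimension $n\ge3$. For $H=-\Delta+x_1^{12}x_3^4+x_2^4x_3^2$ on $\bR^3$, the right side of \eqref{e:conj} is a positive multiple of $\la^{17/8}$, whereas
\[
N(\la,H)\sim\frac{216}{325\pi}\,\Tr\Bigl[\Bigl(-\frac{d^2}{du^2}+u^4\Bigr)^{-1}\Bigr]\,\la^{25/12}.
\]
\end{enumerate}
\end{thm}

We do not classify the inhomogeneous fields for which \eqref{e:conj} remains true. Theorem \ref{t:main} gives the asymptotics in either case.

\subsection{Polynomial measures}\label{ss:poly}
Let $W=\bR^D$ carry dilations $\de_tw=(t^{e_1}w_1,\dots,t^{e_D}w_D)$ with positive rational $e_k$. Choose a positive integer $N_0$ such that all $N_0/e_k$ are even integers. Put $\rho(w)=(\sum_kw_k^{N_0/e_k})^{1/N_0}$, so that $\rho(\de_tw)=t\rho(w)$.

Let $W_+\subset W$ be closed and dilation invariant, and let $\Sigma=W_+\cap\{\rho=1\}$. Let $\varphi:\bR^N\to W$, $N\ge1$, be a proper polynomial map with values in $W_+\setminus\{0\}$. We write
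\[
\varphi(x)=\de_{R(x)}\om(x),\qquad R(x)=\rho(\varphi(x)),\quad\om(x)\in\Sigma.
\]
A function $h(s,\om)$ on $\{\Re s>0\}\times\Sigma$ is \emph{admissible} if it is holomorphic in $s$ and its H\"older norm $\|h(s,\cdot)\|_{C^{1/2}(\Sigma)}$ is polynomially bounded in every strip $0<c_1\le\Re s\le c_2$.

Let $c>0$. We say that an integral $Z(s)$ has \emph{type} $(c,\ell,A)$ if it converges absolutely for $\Re s>c$ and, for some $0<\eps_0<c$:
\begin{itemize}
\item $(s-c)^{\ell+1}Z(s)$ extends holomorphically to $\Re s>c-\eps_0$;
\item this extension is polynomially bounded for $c-\eps_0<\Re s\le c+1$;
\item its value at $s=c$ is $\ell!\,A$ (possibly zero).
\end{itemize}

\begin{prop}\label{p:poly}
There are a rational $c>0$, an integer $0\le\ell\le N-1$ and a nonzero finite positive measure $\sg_\Sigma$ on $\Sigma$ with the following properties.
\begin{enumerate}[(a)]
\item For admissible $h$, the integral $\int_{\bR^N}R(x)^{-s}h(s,\om(x))\,dx$ has type $(c,\ell,A)$, where $A=\int h(c,\om)\,d\sg_\Sigma(\om)$.
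\item Let $\sg$ be the image of $t^{c-1}dt\,d\sg_\Sigma(\om)$ under $(t,\om)\mapsto\de_t\om$. For $F\in C_c(W)$,
\[
\lim_{\la\to+\infty}\la^{-c}(\log\la)^{-\ell}\int F(\de_{1/\la}\varphi(x))\,dx=\int F\,d\sg.
\]
\end{enumerate}
\end{prop}

\begin{lem}\label{l:taub}
Let $\cN$ be a nondecreasing function on $(0,\infty)$ that vanishes near $0$. Suppose that $Z(s)=\int\la^{-s}d\cN(\la)$ has type $(c,\ell,A)$. Then for some $\eps>0$,
\[
\cN(\la)=\operatorname*{Res}_{s=c}\frac{Z(s)\la^s}{s}+O(\la^{c-\eps}).
\]
The residue equals $\la^cP(\log\la)$, where $P(u)=(A/c)u^\ell+{}$terms of lower degree.
\end{lem}

Both statements follow classical lines. The proposition uses the method of Atiyah \cite{At} and Bernstein and Gelfand \cite{BG}; Chambert-Loir and Tschinkel \cite{CT} obtain limit measures in the same way. The lemma is a Tauberian theorem of Landau's type. Appendix \ref{s:B} contains proofs of the versions needed here.

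\section{Verification of the asymptotic formulas}\label{s:proof}

\subsection{The general outline}
We shall write $\Tr H^{-s}$ as an integral of the kind considered in Proposition \ref{p:poly}. We take $W=\cP$, $W_+=\cP_+$ and $\varphi(x)=\tau_xp$, with linear coordinates that diagonalize $\de_t$. The weights then lie in $[1,1+m/2]$. The work consists in proving admissibility, for which we need estimates that are uniform over the whole cone $\cP_+$.

For $q\in\cP_+$ we use the gauge $a_k(x)=\sum_j\int_0^1ux_jb_{jk}(ux)\,du$, which is linear in $q$. The operator $H_q\ge0$ is essentially self-adjoint on $C_c^\infty$. Its heat kernel is continuous and is given by the Feynman--Kac--It\^o formula \cite{Si2,BHL}:
\begin{equation}\label{e:FKI}
e^{-tH_q}(x,y)=g_t(x-y)\,\mathbb E\,e^{-S},\qquad S=\int_0^tV(X_u)\,du-i\int_0^ta(X_u)\circ dX_u.
\end{equation}
Here $g_t(x)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$, and $X$ is the corresponding Brownian bridge from $x$ to $y$. Since $\Re S\ge0$, the kernel is bounded in modulus by $g_t(x-y)$.

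Put $k_q^t=e^{-tH_q}(\cdot,0)\in L^2$ and $K(q)=e^{-H_q}(0,0)$. Let $de_q(E)$ be $e^{2tE}$ times the spectral measure of $H_q$ in the vector $k_q^t$. By the semigroup law this positive measure does not depend on $t$, and $\int e^{-tE}de_q(E)=e^{-tH_q}(0,0)$.

The diagonal of the heat kernel is gauge invariant. Translating and rescaling the variable therefore gives
\begin{equation}\label{e:cov}
e^{-tH_q}(x,x)=t^{-n/2}K(\de_t\tau_xq).
\end{equation}
Write $K_f(q)=\int f\,de_q$. By \eqref{e:cov} and the uniqueness of Laplace transforms,
\begin{equation}\label{e:scale}
\int f(tE)\,de_q(E)=t^{-n/2}K_f(\de_tq).
\end{equation}

\subsection{Decay for large fields}
The first lemma is a uniform version of the lower bound of \cite{HM,MN}. We include a proof in the manner of Fefferman and Phong \cite{Fe}.

\begin{lem}\label{l:lower}
There is $C=C(n,m)$ such that for all $q\in\cP_+$ and all $v$ in the form domain of $H_q$,
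\[
\int\rho(\tau_xq)|v(x)|^2dx\le C\|H_q^{1/2}v\|^2.
\]
\end{lem}

\begin{proof}
Write $\mathcal E(v)=|(\nabla+ia)v|^2+V|v|^2$. The lowest Neumann eigenvalue of $\int\mathcal E(v)$ on the unit ball is continuous in $q$. If it vanishes, an eigenfunction satisfies $(\nabla+ia)v=0$ and $Vv=0$. Then $v$ is smooth, $|v|$ is a nonzero constant, and taking commutators gives $b_{jk}v=0$. Thus $q=0$. It follows that this eigenvalue has a positive lower bound on the compact set $\Sigma$. Compactness also gives $\rho(\tau_yq)\asymp1$ for $q\in\Sigma$ and $|y|\le1$.

Now let $q\ne0$ and $r(x)=\rho(\tau_xq)^{-1/2}$. Apply these two facts to $\de_{r(x)^2}\tau_xq\in\Sigma$. We obtain $C_0^{-1}\le r(y)/r(x)\le C_0$ whenever $|y-x|\le r(x)$, and
\[
\int_{|y-x|\le r(x)}r(y)^{-2}|v(y)|^2dy\le C\int_{|y-x|\le r(x)}\mathcal E(v)\,dy.
\]
Multiply by $r(x)^{-n}$ and integrate in $x$. On both sides there appears the weight $\int_{\{x:\,|x-y|\le r(x)\}}r(x)^{-n}dx$. Its domain of integration lies between the balls of radii $r(y)/C_0$ and $C_0r(y)$ about $y$, and $r(x)\asymp r(y)$ on that domain. So the weight is $\asymp1$.
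\end{proof}

\begin{lem}\label{l:decay}
For every $M$ we have $0<K(q)\le C_M(1+|q|)^{-M}$ on $\cP_+$.
\end{lem}

\begin{proof}
By \eqref{e:FKI}, $K$ is bounded and continuous, and $K(\de_tq)\to(4\pi)^{-n/2}$ as $t\to0$. Hence $e_q\ne0$, and so $K(q)>0$.

Let $|q|$ be large and $T=|q|^{1/(2m)}$. Since $|q|\le C(1+|x|)^m|\tau_xq|$, for $|x|\le T$ we have $|\tau_xq|\ge C^{-1}|q|^{1/2}$. For these $x$ it follows that $\rho(\tau_xq)\ge C^{-1}|q|^{1/(m+2)}$.

Fix an integer $J\ge1$ and set $v_j=k_q^{1/4+j/(4J)}$ for $0\le j\le J$. By the spectral theorem, $\|H_q^{1/2}v_{j+1}\|\le C_J\|v_j\|$. Using Lemma \ref{l:lower} for $|x|\le T$ and the Gaussian bound for $|x|>T$, we get
\[
\|v_{j+1}\|^2\le C_J|q|^{-1/(m+2)}\|v_j\|^2+Ce^{-T^2/2}.
\]
Since $\|v_0\|\le C$ and $\|v_J\|^2=K(q)$, iteration gives $K(q)\le C_J|q|^{-J/(m+2)}$.
\end{proof}

\subsection{Dependence on the fields}
The next proof adapts the functional calculus of Dixmier and Hulanicki (cf.\ \cite{Hu}).

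\begin{lem}\label{l:lip}
For $f\in C_c^\infty((1,2))$ and $q,q'\in\cP_+$,
\[
|K_f(q)|\le e^2\|f\|_\infty K(q),\qquad|K_f(q)-K_f(q')|\le C\|f\|_{C^{m+5}}|q-q'|.
\]
\end{lem}

\begin{proof}
The first bound holds because $e_q$ is positive. For the second, put $A_q=e^{-H_q}$ and $k_q=k_q^1$.

In \eqref{e:FKI} with $t=1$, write $X_u=x+u(y-x)+X_u^0$, where $X^0$ is the bridge from $0$ to $0$. Then $S$ is linear in $q$ and polynomial of degree at most $m+2$ in $(x,y)$, with integrable random coefficients. The function $e^{-S}$ is $1$-Lipschitz on $\Re S\ge0$, so
\[
|A_q(x,y)-A_{q'}(x,y)|\le C|q-q'|(1+|x|+|y|)^{m+2}g_1(x-y).
\]
Setting $y=0$, and applying Schur's test, we find
\begin{equation}\label{e:diff}
\begin{gathered}
\|k_q-k_{q'}\|\le C|q-q'|,\\
\|(A_q-A_{q'})v\|\le C|q-q'|\,\|(1+|x|)^{m+2}v\|.
\end{gathered}
\end{equation}

For $0<\eta\le1$, let $A_q^\eta$ be the operator with kernel $e^{\eta|x|}A_q(x,y)e^{-\eta|y|}$. The kernel of $A_q^\eta-A_q$ is bounded by $\eta|x-y|e^{|x-y|}g_1(x-y)$, whence $\|A_q^\eta-A_q\|\le C\eta$. As $A_q$ is self-adjoint, $\|e^{iuA_q^\eta}\|\le e^{C\eta|u|}$ for real $u$. Moreover,
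\[
e^{iuA_q}k_q=e^{-\eta|x|}e^{iuA_q^\eta}\bigl(e^{\eta|x|}k_q\bigr),\qquad\|e^{\eta|x|}k_q\|\le C.
\]
Choosing $\eta=(1+|u|)^{-1}$ gives
\[
\|(1+|x|)^{m+2}e^{iuA_q}k_q\|\le C(1+|u|)^{m+2},
\]
uniformly in $q$. By Duhamel's formula and \eqref{e:diff},
\begin{equation}\label{e:duh}
\|(e^{iuA_q}-e^{iuA_{q'}})k_{q'}\|\le C|q-q'|(1+|u|)^{m+3}.
\end{equation}

Finally, let $F(y)=y^{-2}f(-\log y)$, extended by zero to $\bR$, and write $F(y)=\int\hat F(u)e^{iuy}du$. Then $|\hat F(u)|\le C\|f\|_{C^{m+5}}(1+|u|)^{-m-5}$, and
\[
K_f(q)=\langle F(A_q)k_q,k_q\rangle=\int\hat F(u)\langle e^{iuA_q}k_q,k_q\rangle\,du.
\]
The claim follows from \eqref{e:diff} and \eqref{e:duh}.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Adding a constant $C$ to $V$ translates $\sg_\la$ by the vector $(C/\la,0)\in\cP$, which does not affect the weak limit. It also shifts $\la$ by $C$ in \eqref{e:main}, which is harmless if $\eps<1$. So we may assume that $p\in\cP_+$.

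The map $\varphi(x)=\tau_xp$ never vanishes, and it is proper because $\Psi^*\to\infty$. Let $c,\ell,\sg_\Sigma,\sg$ be given by Proposition \ref{p:poly}, and put $\theta=c+n/2$. Part (a) follows from Proposition \ref{p:poly}(b) and \eqref{e:sg}.

For $q\in\cP_+\setminus\{0\}$ and $\Re s>0$, set
\begin{equation}\label{e:h1}
h(s,q)=\int E^{-s-n/2}de_q(E)=\frac1{\Gamma(s+n/2)}\int_0^\infty t^{s-1}K(\de_tq)\,dt.
\end{equation}
The integrals converge absolutely by Lemma \ref{l:decay}; in particular $e_q$ has no atom at $0$. Clearly $h(s,\de_tq)=t^{-s}h(s,q)$.

By \eqref{e:cov} and Lemma \ref{l:decay}, $\Tr e^{-tH}=\int e^{-tH}(x,x)\,dx$ is finite, since a large negative power of $R$ is integrable. Comparing Laplace transforms gives $dN(\cdot,H)=\int e_{\tau_xp}\,dx$. By Lemma \ref{l:lower}, the spectrum of $H$ is bounded away from $0$. Therefore, for $\Re s>c$,
\begin{equation}\label{e:zeta}
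\Tr H^{-s-n/2}=\int R(x)^{-s}h(s,\om(x))\,dx.
\end{equation}

We claim that $h$ is admissible. Formula \eqref{e:h1} shows holomorphy, but it does not give polynomial bounds, because $1/\Gamma$ grows exponentially on vertical lines. Choose $0\le\chi\in C_c^\infty((1,2))$ with $\int\chi(t)\,dt/t=1$, and put $f_s(E)=E^{-s}\chi(E)$. Then
\begin{equation}\label{e:power}
E^{-s}=\int_0^\infty t^{s-1}f_s(tE)\,dt.
\end{equation}
Together with \eqref{e:scale}, this yields
\[
h(s,\om)=\int_0^\infty t^{s-1}K_f(\de_t\om)\,dt,\qquad f=f_{s+n/2}.
\]
Let $s$ vary in a strip $0<c_1\le\Re s\le c_2$, and let $\om,\om'\in\Sigma$. Lemmas \ref{l:decay} and \ref{l:lip} give $|K_f(\de_t\om)|\le C_M(1+t)^{-M}$ for every $M$, and also
\[
|K_f(\de_t\om)-K_f(\de_t\om')|\le C(1+|s|)^{m+5}(1+t)^{1+m/2}|\om-\om'|.
\]
Taking the geometric mean of the two resulting bounds for the difference, we obtain, for every $M$,
\[
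|K_f(\de_t\om)-K_f(\de_t\om')|\le C_M(1+|s|)^{(m+5)/2}(1+t)^{-M}|\om-\om'|^{1/2}.
\]
Integration in $t$ proves the claim.

By \eqref{e:zeta} and Proposition \ref{p:poly}(a), $\int\la^{-s}dN(\la,H)$ has type $(\theta,\ell,A)$. By \eqref{e:h1},
\[
A=\int h(c,\om)\,d\sg_\Sigma=\frac1{\Gamma(\theta)}\int K\,d\sg,
\]
which is finite and positive by Lemma \ref{l:decay}. Lemma \ref{l:taub} now gives (b), with $C_H=A/\theta$.

The measure $\sg$ inherits translation invariance from $\sg_\la$. Proposition \ref{p:trace}, formula \eqref{e:cov} and the homogeneity of $\sg$ give
\[
\int\Tr e^{-tH_\Theta}\,d\nu_\infty=t^{-n/2}\int K(\de_tq)\,d\sg(q)=\Gamma(\theta+1)\,C_H\,t^{-\theta}.
\]
Inverting the Laplace transform proves (c).\qed

\subsection{Proof of Theorem \ref{t:rock}}
We use the following known facts.
\begin{enumerate}[(i)]
\item There is a proper polynomial map $\varphi:\bR^{\dim\Om}\to\fg^*$ with image $\Om$ that carries Lebesgue measure to $\mu_\Om$ (see \cite{CG} and \cite[\S1.7]{BL}).
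\item If $\Theta\ne\{0\}$, the spectrum of $\cR_\Theta$ is discrete and contained in $(0,\infty)$ \cite{HJL}.
\item (Hulanicki \cite{Hu}; see also \cite[Chapter 4]{FR}.) For $f\in C_c^\infty((0,\infty))$, the operator $f(\cR)$ is given by a Schwartz function $k_f$ on $G$, which acts as $f(\cR_\Theta)$ in the representation attached to $\Theta$. For $f$ supported in $[1,2]$, each Schwartz seminorm of $k_f$ is bounded by a multiple of some $C^M$ norm of $f$.
\item (Kirillov's character formula \cite{Ki,CG}.) Put $\hat k_f(w)=\int_\fg k_f(\exp X)e^{i\langle w,X\rangle}dX$. Then $\Tr f(\cR_\Theta)=\int\hat k_f\,d\mu_\Theta$.
\end{enumerate}
Apply Proposition \ref{p:poly} to $\varphi$, with $W_+=W=\fg^*$. This gives $\theta=c$, $\ell$ and $\mu_\infty=\sg$. The homogeneity of $\cR$ implies $\hat k_{f(t\,\cdot)}=\hat k_f\circ\de_t$. By (iii), the function
\[
h(s,\om)=\int_0^\infty t^{s-1}\hat k_{f_s}(\de_t\om)\,dt
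\]
is admissible. By \eqref{e:power} and (iv), $\Tr\cR_\Om^{-s}=\int R(x)^{-s}h(s,\om(x))\,dx$ for $\Re s>\theta$, all integrals being absolutely convergent. Proposition \ref{p:poly} and Lemma \ref{l:taub} give the expansion. The coefficient of $\la^\theta(\log\la)^\ell$ is $\theta^{-1}\int\hat k_{f_\theta}\,d\mu_\infty$.

To identify it, let $\cN(\la)=\int N(\la,\cR_\Theta)\,d\nu_\infty$. By (ii) and $\mu_\infty(\{0\})=0$, the measure $d\cN=\int dN(\cdot,\cR_\Theta)\,d\nu_\infty$ is nonzero and is carried by $(0,\infty)$. For $0\le f\in C_c^\infty((0,\infty))$, fact (iv) gives
\[
\int f(tE)\,d\cN(E)=\int\hat k_f\circ\de_t\,d\mu_\infty=t^{-\theta}\int\hat k_f\,d\mu_\infty<\infty.
\]
Hence $\cN(\la)=\cN(1)\la^\theta$ with $0<\cN(1)<\infty$. It follows that $\int\hat k_{f_\theta}\,d\mu_\infty=\int f_\theta\,d\cN=\theta\,\cN(1)$.\qed

\smallskip
Applying Proposition \ref{p:poly}(b) to the map in (i), which exists for any nilpotent Lie algebra, with all weights equal to $1$, we also obtain Theorem \ref{t:conj}(a).

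\section{Homogeneous potentials}\label{s:hom}

In this section we prove Theorem \ref{t:conj}(b).

\subsection{Comparison of the two scalings}
Let $p$ be homogeneous of degree $d$, and put $\Lambda=\la^{1+d/2}$. Then
\[
(\de_{1/\la}\tau_xp)(u)=\la^{-1}p(x+\la^{-1/2}u)=\Lambda^{-1}p(\la^{1/2}x+u).
\]
By \eqref{e:sg} and \eqref{e:sg0}, this means that $\sg_\la=\sg_\Lambda^0$. Set
\[
c=\theta-n/2,\qquad c_0=\frac{\theta}{1+d/2},\qquad\kappa=(1+d/2)^\ell.
\]
Theorem \ref{t:main}(a) shows that $\Lambda^{-c_0}(\log\Lambda)^{-\ell}\sg_\Lambda^0\to\kappa^{-1}\sg$. Thus $\alpha=n+c_0$, $\beta=\ell$ and $\mu_\infty=\kappa\mu_0$. Now \eqref{e:conj} is Theorem \ref{t:main}(c). The same limit shows that $\sg(tA)=t^{c_0}\sg(A)$, in addition to $\sg(\de_tA)=t^c\sg(A)$.

\subsection{The ratio $G_2/G_1$}\label{ss:ratio}
Write $\Phi^*(x)=\Phi(\tau_xp)$ and $\Psi^*(x)=\Psi(\tau_xp)$, where $\Phi(q)$ and $\Psi(q)$ are the defining sums for $q$, evaluated at the origin. Then $\Phi(tq)=t^{1/2}\Phi(q)$ and $\Psi(\de_tq)=t^{1/2}\Psi(q)$.

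The sets $U_1=\{\Phi\le1\}$ and $U_2=\{\Psi\le1\}$ are compact neighborhoods of $0$. By the two homogeneity properties of $\sg$, they have positive measure and null boundary. Hence
\[
\frac{G_2(\la^{1/2})}{G_1(\la^{1/2})}=\frac{\la^{-n/2}\sg_\la(U_2)}{\sg_\la^0(U_1)}\sim\kappa\,\la^{c-c_0}\,\frac{\sg(U_2)}{\sg(U_1)}.
\]
Since $\Psi\le\Phi+C$, we have $G_2(\la+C)\ge G_1(\la)$, and so $c\ge c_0$. If $c>c_0$, the degeneration is strong.

Suppose that $c=c_0$. Then $\sg$ is invariant under $q\mapsto t^{-2}\de_{t^2}q=q(t\,\cdot)$. As $t\to\infty$, the sets $\{q\mid q(t\,\cdot)\in U_j\}$ decrease to the set of constant fields in $U_j$. This set is the same for $j=1$ and $j=2$. Therefore $\sg(U_1)=\sg(U_2)$, and $G_2/G_1\to\kappa$.\qed

\smallskip
For the magnetic field $x_1^kx_2^k$ in the plane one has $d=2k$ and $\beta=1$. We recover the value $\kappa=k+1$ found in \cite[\S5.2]{BL}.

\section{Examples of Schr\"odinger operators with degenerate potentials}\label{s:ex}

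\subsection{Sums of even monomials}
For these potentials the exponents are found by linear programming.

\begin{prop}\label{p:newton}
Let $B=0$ and let $V=\sum_{\ga\in A}c_\ga x^\ga$ be a finite sum with $c_\ga>0$. Assume that all entries of each $\ga\in A$ are even, and that every variable occurs in $V$. Then $\theta$ is the maximum of $w_1+\dots+w_n$ on the polytope
\[
\Pi=\{w\in[0,\infty)^n\mid\langle\ga,w\rangle\le1+|\ga|/2\ \text{ for all }\ga\in A\},
\]
and $\ell$ is the dimension of the face on which the maximum is attained.
\end{prop}

\begin{proof}
Put $X_j=1+\la^{1/2}|x_j|$. The supremum of $\de_{1/\la}\tau_xV$ on $[-1,1]^n$ equals $\sum c_\ga\la^{-1-|\ga|/2}X^\ga$. This supremum is a norm on polynomials, so $x\mapsto\tau_xV$ is proper and the spectrum is discrete.

By Theorem \ref{t:main}(a), $\sg_\la(U)\asymp\la^\theta(\log\la)^\ell$ for each bounded neighborhood $U$ of $0$. Substituting $X_j=\la^{w_j}$, we get
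\begin{align*}
\la^\theta(\log\la)^\ell&\asymp\la^{n/2}\meas\{x\mid X^\ga\le\la^{1+|\ga|/2}\ \text{for all }\ga\in A\}\\
&=(2\log\la)^n\int_\Pi\la^{w_1+\dots+w_n}dw.
\end{align*}
Let $\theta'$ be the maximum and $\ell'$ the dimension of the maximizing face. For small $u>0$, the slice $\Pi\cap\{\sum w_j=\theta'-u\}$ has $(n-1)$-dimensional volume $\asymp u^{n-1-\ell'}$. So the last expression is $\asymp\la^{\theta'}(\log\la)^{\ell'}$.
\end{proof}

For $V=x_1^2\cdots x_n^2$ we get $\ell=n-1$, so the bound on $\ell$ in Theorem \ref{t:main} is sharp.

\subsection{Strong degeneration with a logarithm}
Let $V=x_1^2x_2^2x_3^4$, a potential of the kind studied in \cite{CR}. The polytope is given by $2w_1+2w_2+4w_3\le5$, so $\theta=5/2$ and $\ell=1$. Since $d=8$, we have $\kappa=5$ and $c=1>c_0=1/2$. By \S\ref{ss:ratio}, the degeneration is strong. This proves Theorem \ref{t:conj}(c).

\subsection{An inhomogeneous example}
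We now prove Theorem \ref{t:conj}(d). The potential $V=x_1^{12}x_3^4+x_2^4x_3^2$ is quasi-homogeneous with weights $(1/24,3/16,1/8)$, and $H=-\Delta+V$ has discrete spectrum.

For even $k$, put $T_k=-d^2/du^2+u^k$. Its $j$-th eigenvalue is $\asymp j^{2k/(k+2)}$. For $g>0$, the operator $-d^2/du^2+gu^k$ is unitarily equivalent to $g^{2/(k+2)}T_k$.

\smallskip
\emph{The graded limit.} Substitute $x=(\la^{-5/12}X_1,\la^{-1/2}X_2,\la^{3/2}X_3)$. Then $\la^{3/2}dx=\la^{25/12}dX$, and
\[
(\de_{1/\la}\tau_xV)(u)=(X_1+\la^{-1/12}u_1)^{12}(X_3+\la^{-2}u_3)^4+(X_2+u_2)^4(X_3+\la^{-2}u_3)^2.
\]
This polynomial tends to $q_X(u)=X_1^{12}X_3^4+(X_2+u_2)^4X_3^2$. If it lies in a fixed bounded set, evaluation at $u=(0,\pm1,0)$ shows that
\begin{equation}\label{e:dom}
|X_3|\le C,\qquad|X_1|\le C|X_3|^{-1/3},\qquad|X_2|\le C|X_3|^{-1/2}.
\end{equation}
The region \eqref{e:dom} has finite measure, because $1/3+1/2<1$. By dominated convergence, $\theta=25/12$, $\ell=0$, and $\sg$ is the image of $dX$ under $X\mapsto q_X$. Integrating first in $X_2$, we find
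\[
\int K\,d\sg=\frac1{4\pi}\iint e^{-X_1^{12}X_3^4}\,\Tr e^{-|X_3|^{2/3}T_4}\,dX_1\,dX_3=\frac{3\,\Gamma(13/12)}{2\pi}\Tr T_4^{-1}.
\]
Since $\Gamma(37/12)=\frac{325}{144}\Gamma(13/12)$, Theorem \ref{t:main} gives the stated asymptotics.

\smallskip
\emph{The limit \eqref{e:mu0}.} Substitute $x=(X_1,\la^{1/8}X_2,\la^{1/4}X_3)$. Then $dx=\la^{3/8}dX$, and
\[
\la^{-1}V(x+u)=(X_1+u_1)^{12}(X_3+\la^{-1/4}u_3)^4+(X_2+\la^{-1/8}u_2)^4(X_3+\la^{-1/4}u_3)^2.
\]
This tends to $q_X^0(u)=(X_1+u_1)^{12}X_3^4+X_2^4X_3^2$, and evaluation at $u=(\pm1,0,0)$ again gives \eqref{e:dom}. Hence $\alpha=27/8$, $\beta=0$ and $\mu_0=(2\pi)^{-3}d\xi\otimes\sg^0$, where $\sg^0$ is the image of $dX$ under $X\mapsto q_X^0$. By Proposition \ref{p:trace},
\begin{align*}
\int\Tr e^{-tH_\Theta}\,d\nu_0&=\frac1{4\pi t}\iint e^{-tX_2^4X_3^2}\,\Tr e^{-t|X_3|^{4/7}T_{12}}\,dX_2\,dX_3\\
&=C\,t^{-1-1/4-7/8}\,\Tr T_{12}^{-7/8}.
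\end{align*}
The last trace is finite, since $\frac{12}7\cdot\frac78>1$. So $\int N(\la,H_\Theta)\,d\nu_0$ is a positive multiple of $\la^{17/8}$. It exceeds $N(\la,H)$ by a factor of order $\la^{1/24}$, and \eqref{e:conj} fails for every $\kappa$.

For $n>3$, add $x_4^2+\dots+x_n^2$ to $V$, and substitute $x_j=\la^{1/2}X_j$ for $j\ge4$ in both computations. The exponents $25/12$ and $17/8$ both increase by $n-3$.\qed

\appendix
\section{Representation theory}\label{s:A}

Here we prove Proposition \ref{p:trace}.

\subsection{Reduction to one translation orbit}
Each element of $\exp\fg$ acts on $(\xi,q)$ by applying some $\tau_x$ to $q$ and shifting $\xi$ by a vector that depends only on $q$. Thus $d\xi\otimes\sg$ is invariant, and $\nu$ is defined.

The action of the $\tau_x$ on $\cP$ is unipotent. Its orbits are therefore closed and admit a Borel cross-section \cite[\S3.1]{CG}. The stabilizer of $q$ is the subspace $E=\{v\in\bR^n\mid\partial_vq=0\}$. Disintegrating over the cross-section, we write $\sg$ as an integral of invariant measures on single orbits. Both sides of the identity respect this decomposition, the left side by the uniqueness of quotient measures. So we may assume that $\sg$ is the image of Lebesgue measure on $E^\perp$ under $x'\mapsto\tau_{x'}q$, for one $q\in\cP_+$.

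\subsection{Coadjoint orbits and Kostant measures}
The coefficients of $B$ depend only on $x'\in E^\perp\cong\bR^k$. Split $B$ according to the number of differentials along $E$. The equation $dB=0$ shows that each of the three parts is closed, and that the part with two such differentials is constant. Choose orthonormal coordinates $(y,y',z)\in\bR^r\times\bR^r\times\bR^l$ on $E$ in which this constant part is $\sum_{j\le r}b_j\,dy_j\wedge dy_j'$, with $b_j>0$. Then $B$ has a potential
\begin{equation}\label{e:gauge}
\tilde a(x')+\sum_{j\le r}b_jy_j\,dy_j',
\end{equation}
where the $n$ components of $\tilde a$ are polynomials in $x'$ that vanish at $0$.

For $\eta\in\bR^l$, let $f_\eta=((0,0,0,\eta),q)\in\fg^*$. Let $\fh$ be the ideal spanned by $\cP^*$ and the $L_j$ in the directions $y'$ and $z$. It is isotropic for the form $f_\eta([\cdot,\cdot])$. If $\sum v_jL_j$ is orthogonal to $\cP^*$, then $v\in E$. If it is also orthogonal to the directions $y'$, then $v$ has no $y$-component. Hence $\fh$ is a polarization.

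By \cite[Propositions 2.4, 2.6--2.8]{BL}, the corresponding representation acts on functions of $(x',y)$, up to gauge, by
\begin{gather*}
Y\mapsto iY(\tau_{x'}q),\qquad L_j\mapsto i\bigl(D_j+\tilde a_j(x')\bigr),\\
(D_1,\dots,D_n)=\bigl(-i\partial_{x'},\,-i\partial_y,\,(b_jy_j)_{j\le r},\,\eta\bigr).
\end{gather*}
By the same propositions, its orbit and Kostant measure are
\[
\Theta_\eta=\{(\xi,\tau_{x'}q)\mid\xi_z=\eta+\tilde a_z(x')\},\qquad
\mu_{\Theta_\eta}=\frac{dx'\,d\xi_{x'}\,d\xi_y\,d\xi_{y'}}{(2\pi)^{k+r}\,b_1\cdots b_r}.
\]
Since $n=k+2r+l$, the quotient measure is $d\nu=(2\pi)^{-r-l}b_1\cdots b_r\,d\eta$.

\subsection{Comparison of traces}
In the gauge \eqref{e:gauge}, $H_q$ commutes with translations in $(y',z)$. The Fourier transform in these variables decomposes it into operators $H(\zeta,\eta)$. Here $H(\zeta,\eta)$ is obtained from $H_{\Theta_\eta}$ by the shift $y_j\mapsto y_j+\zeta_j/b_j$.

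Let $\chi_E$ and $\chi_y$ be the indicator functions of the unit cubes in the variables $(y,y',z)$ and $y$, respectively. The diagonal of $e^{-tH_q}$ depends only on $x'$. Plancherel's theorem for Hilbert--Schmidt norms therefore gives
\begin{align*}
\int e^{-tH_{\tau_{x'}q}}(0,0)\,dx'&=\|e^{-tH_q/2}\chi_E\|_{HS}^2\\
&=(2\pi)^{-r-l}\iint\|e^{-tH(\zeta,\eta)/2}\chi_y\|_{HS}^2\,d\zeta\,d\eta\\
&=(2\pi)^{-r-l}b_1\cdots b_r\int\Tr e^{-tH_{\Theta_\eta}}\,d\eta.
\end{align*}
In the last step we used $\int\chi_y\bigl((y_j-\zeta_j/b_j)_j\bigr)\,d\zeta=b_1\cdots b_r$. This is the required identity.\qed

\section{Auxiliary computations}\label{s:B}

\subsection{Proof of Lemma \ref{l:taub}}
Choose $0\le\psi\in C_c^\infty((-1,1))$ with $\int\psi=1$, and put $\tilde\psi(s)=\int e^{su}\psi(u)\,du$. For $0<\eta<1$, Mellin inversion gives
\[
\cN_\eta(\la):=\int\cN(\la e^{\eta u})\psi(u)\,du=\frac1{2\pi i}\int_{\Re s=c+1}Z(s)\tilde\psi(\eta s)\la^s\frac{ds}s.
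\]
Move the contour to $\Re s=c-\eps_0/2$. On that line $Z(s)=O((1+|s|)^M)$ for some $M\ge0$, and $\tilde\psi$ decays rapidly in vertical strips. So the new integral is $O(\la^{c-\eps_0/2}\eta^{-M-1})$.

The Taylor coefficients of $\tilde\psi(\eta s)-1$ at $s=c$ are $O(\eta)$. Hence the residue picked up is $\la^cP(\log\la)+O(\eta\la^c(\log\la)^\ell)$. By monotonicity, $\cN_\eta(\la e^{-\eta})\le\cN(\la)\le\cN_\eta(\la e^\eta)$. Thus
\[
\cN(\la)=\la^cP(\log\la)+O\bigl(\eta\la^c(\log\la)^\ell+\la^{c-\eps_0/2}\eta^{-M-1}\bigr).
\]
Take $\eta=\la^{-\eps_0/(2M+4)}$. The top coefficient of $P$ is read off from the Laurent expansion of $Z$.\qed

\subsection{Proof of Proposition \ref{p:poly}(a)}
We use Hironaka's theorem \cite{Hi} in the following form (cf.\ \cite{At}). Given finitely many nonzero polynomials on $\bR^N$, there is a birational morphism from a compact nonsingular real algebraic variety to $\bR\mathbb P^N\supset\bR^N$ with this property: near each point, in suitable analytic coordinates centered there, the pullbacks of the polynomials and the density of the pullback of $dx_1\wedge\dots\wedge dx_N$ are Laurent monomials times nonvanishing analytic functions.

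Apply this to $R^{N_0}$ and to the nonzero components of $\varphi$. Take a finite partition of unity in which each function is positive at the center of its chart, and split the charts into orthants. Then $dx$ becomes a finite sum of images of measures
\[
\psi(y)\prod_jy_j^{g_j-1}\,dy\quad\text{on }(0,1)^N.
\]
Here $g_j\in\bZ$, the function $\psi\ge0$ is smooth on the closed cube, and $\psi(0)>0$. On each cube,
\[
R=u(y)\prod_jy_j^{-k_j},\qquad k_j\in\bQ,
\]
where $u>0$ is smooth on the closed cube. Since $R$ is bounded away from zero, $k_j\ge0$.

Each nonzero component of $\om=\de_{1/R}\varphi$ is a monomial with rational exponents times a nonvanishing smooth function. These exponents are nonnegative, because $\om$ is bounded. After replacing each $y_j$ by a suitable integer power of itself, we may assume that $\om$ is a smooth map of the closed cube with values in $\Sigma$.

The sets $\{R\le\la\}$ have finite measure and $\psi(0)>0$, so $k_j=0$ implies $g_j>0$. Since $R$ is unbounded, some $k_j$ is positive on some cube. Let $c$ be the maximum of $-g_j/k_j$ over all cubes and all $j$ with $k_j>0$. For each cube put $I=\{j\mid ck_j+g_j=0\}$, and let $\ell+1$ be the largest cardinality of these sets. Then $ck_j+g_j>0$ for $j\notin I$, and $\int R^{-s}dx$ converges for $s>c$. That integral diverges for small $s>0$, as $R$ grows at most polynomially. Hence $c>0$.

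The contribution of one cube to our integral is
\[
\int\prod_jy_j^{sk_j+g_j-1}F_s(y)\,dy,\qquad F_s(y)=u(y)^{-s}h(s,\om(y))\psi(y).
\]
The norm $\|F_s\|_{C^{1/2}}$ is polynomially bounded in strips. Let $E_j$ be the operation of setting $y_j=0$, and decompose
\[
F_s=\sum_{J\subset I}F_{s,J},\qquad F_{s,J}=\prod_{j\in J}(1-E_j)\prod_{j\in I\setminus J}E_j\,F_s.
\]
The function $F_{s,J}$ does not depend on $y_j$ for $j\in I\setminus J$. For $J\ne\emptyset$,
\[
|F_{s,J}(y)|\le2^N\|F_s\|_{C^{1/2}}\min_{j\in J}y_j^{1/2}\le2^N\|F_s\|_{C^{1/2}}\prod_{j\in J}y_j^{1/(2N)}.
\]
Integrating out the variables in $I\setminus J$, we write the contribution as
\[
\sum_{J\subset I}\ \prod_{j\in I\setminus J}\frac1{k_j(s-c)}\int F_{s,J}(y)\prod_{j\notin I\setminus J}y_j^{sk_j+g_j-1}dy_j.
\]
Choose $0<\eps_0<c$ so that, on every cube, $\eps_0k_j<1/(2N)$ for $j\in I$ and $\eps_0k_j<ck_j+g_j$ for $j\notin I$. The remaining integrals are then holomorphic for $\Re s>c-\eps_0$, and are bounded there by $C\|F_s\|_{C^{1/2}}$.

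Only the terms with $\#I=\ell+1$ and $J=\emptyset$ contribute to the coefficient of $(s-c)^{-\ell-1}$. That coefficient is the sum, over those cubes, of
\[
\prod_{j\in I}k_j^{-1}\int\bigl[u^{-c}\,h(c,\om)\,\psi\bigr]_{y_I=0}\prod_{j\notin I}y_j^{ck_j+g_j-1}dy_j.
\]
It has the form $\ell!\int h(c,\om)\,d\sg_\Sigma$, where $\sg_\Sigma$ is a finite positive measure independent of $h$. This measure is nonzero because $\psi(0)>0$.\qed

\subsection{Proof of Proposition \ref{p:poly}(b)}
Let $h\ge0$ be a Lipschitz function on $\Sigma$. Apply part (a) and Lemma \ref{l:taub} to $\cN(\la)=\int_{R(x)\le\la}h(\om(x))\,dx$. For every $T>0$ we obtain
\[
\la^{-c}(\log\la)^{-\ell}\cN(T\la)\to\frac{T^c}c\int h\,d\sg_\Sigma.
\]
This is the assertion for $F(\de_t\om)=\mathbf 1_{(0,T]}(t)h(\om)$.

Now let $F\in C_c(W)$ be supported in $\{\rho\le T_0\}$. The function $F(\de_t\om)$ is uniformly continuous on $(0,T_0]\times\Sigma$. It is therefore a uniform limit of linear combinations of the functions just considered, with $T\le T_0$. The normalized masses of $\{\rho\le T_0\}$ stay bounded, by the case $h=1$, so the assertion passes to $F$.\qed

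\end{document}
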